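# Scalar curvature and the extinction of Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a noncollapsed Ricci flow, an upper bound for the scalar curvature at a single point produces a nearby ball on which the full curvature is bounded. Three consequences hold in every dimension, with no curvature assumption. A closed Ricci flow loses all its volume at time $T$ if and only if $R\ge c/(T-t)$ everywhere for $t$ near $T$. At the first singular time, only finitely many components of the regular part meet a given sublevel set of $R$. A Ricci shrinker has zero asymptotic volume ratio if and only if $\inf R>0$.

**Contents**

1. Introduction
2. Preliminaries
3. Ricci curvature along worldlines
4. The one-point estimate
5. The first singular time
6. Ricci shrinkers and ancient flows

## 1. Introduction

A Ricci flow $(M^n,g(t))$ is a family of Riemannian metrics solving
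$$\partial_t g=-2Rc .$$
Suppose that $M$ is closed and that the flow is defined on a maximal interval $[0,T)$ with $T<\infty$. Its *regular part* $\Omega\subset M$ consists of the points having a neighborhood on which the curvature stays bounded as $t\nearrow T$. On $\Omega$ the metrics converge smoothly to a metric $g(T)$. We call the flow *extinct* if its volume $|M|_t$ tends to zero.

In dimension three, the scalar curvature governs the structure of $\Omega$. Perelman [Pe03, Section 3] showed that $\{x\in\Omega: R(x,T)\le r^{-2}\}$ is compact, so this set meets only finitely many components of $\Omega$. His estimate $|\partial_tR|\le CR^2$ at points of large curvature also shows that an extinct flow satisfies $R\ge c/(T-t)$ everywhere for $t$ near $T$. Both facts come from the canonical neighborhood theorem.

In higher dimensions there is no such theorem. In sufficiently high dimension, a singularity can even form while $R$ stays bounded [OAI26]. Lower bounds of order $(T-t)^{-1}$ were obtained by Enders–Müller–Topping [EMT11] at the singular points of Type I flows, and by Buzano–Di Matteo [BD26] at Type I singular points of general flows. For an arbitrary extinct flow, the logarithmic Sobolev inequality forces Perelman's $\lambda$-functional to diverge (cf. [Pe02], [Ye15]), but that argument gives neither a pointwise bound nor the Type I rate.

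In this paper we show that the finiteness of components and the lower bound for extinct flows both hold in all dimensions. In the next two theorems, $A$ is any number with $\boldsymbol\mu(g(0),\tau)\ge -A$ for $0<\tau\le 2T$, where $\boldsymbol\mu$ is Perelman's entropy (2.1). Such a number always exists.

**Theorem 1.1 (Extinction).** *There is $c=c(n,A)>0$ for which the following are equivalent.*

(a) $|M|_t\to0$ *as* $t\nearrow T$.

(b) $\Omega=\emptyset$.

(c) $\min_M R(\cdot,t)\to\infty$ *as* $t\nearrow T$.

(d) $R\ge \dfrac{c}{T-t}$ *on* $M\times[(1-c)T,T)$.

The maximum principle gives $\min R\le n/(2(T-t))$. Hence $\min R$ either stays bounded or blows up at exactly the Type I rate. The new assertion is (d). For the relation between the limiting volume and the regular part, see Fang–Li [FL25].

**Theorem 1.2 (Components of the regular part).** *Let $0<r\le\sqrt T/2$. Every component of $\Omega$ containing a point with $R(\cdot,T)<r^{-2}$ has $g(T)$-volume at least $c(n,A)r^n$. In particular, there are only finitely many such components.*

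Jian–Song [JS26] recently proved $R\le C/(T-t)$ for every finite-time singularity of a compact Kähler–Ricci flow. Theorem 1.1 supplies the opposite inequality in the collapsing case.

**Corollary 1.3.** *If the volume of a compact Kähler–Ricci flow tends to zero at a finite time $T$, then there is $C$ such that*
$$\frac{C^{-1}}{T-t}\le R\le\frac{C}{T-t}$$
*on the whole manifold for $t$ close to $T$.*

Theorems 1.1 and 1.2 follow from one local estimate. It holds for *admissible* flows (cf. Definition 2.1), which include closed flows and the flows generated by arbitrary Ricci shrinkers. The curvature radius $r_{\rm Rm}$ is defined in (2.2).

**Theorem 1.4 (One-point estimate).** *There is $\epsilon=\epsilon(n,A)\in(0,1)$ with the following property. Let $(M^n,g(t))_{t\in I}$ be admissible, with $[t_0-r^2,t_0]\subset I$. Assume $\boldsymbol\mu(g(t),\tau)\ge-A$ for $t\in[t_0-r^2,t_0]$ and $0<\tau\le r^2$. If*
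$$R(x_0,t_0)\le r^{-2},$$
*then there is $y\in B_{t_0}(x_0,r)$ with $r_{\rm Rm}(y,t_0)\ge\epsilon r$. Moreover, $x_0$ is joined to $y$ by a continuous path along which*
$$r_{\rm Rm}(\cdot,t_0)\ge\epsilon\, d_{t_0}(x_0,\cdot).$$

The static Eguchi–Hanson flow shows that one cannot take $y=x_0$, and that linear growth along the path is optimal.

The proof compares two powers of a small parameter $\eta$. After rescaling, $t_0=0$ and $R(x_0,0)$ is very small. This smallness spreads through the heat kernel, and it forces a unit ball at a time near $-\eta$ to have definite volume. Bamler's integral estimate [Bam20b] shows that the part of this ball where $r_{\rm Rm}\lesssim\sqrt\eta$ has volume $O(\eta^{3/4})$. So most of the ball stays regular through time $0$. A Poincaré inequality then selects one large connected piece at each scale.

The closest antecedent is Bamler's analysis of static limits in [Bam20b]. The idea that most worldlines miss the region of large curvature comes from there, and that theory also offers a compactness approach to our Proposition 4.1. We argue directly on the smooth flow.

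A *Ricci shrinker* is a complete $(M^n,g,f)$ with $Rc+\nabla^2f=g/2$ and $R+|\nabla f|^2=f$. Let $p$ be a minimum point of $f$. By an *end* we mean an unbounded component $E$ of some set $\{f>b\}$. Put
$${\rm AVR}(E)=\liminf_{r\to\infty}r^{-n}|E\cap B(p,r)|,\qquad K(E)=\liminf_{E\ni x\to\infty}f(x)R(x),$$
and define ${\rm AVR}(M)$ in the same way.

**Theorem 1.5 (Dichotomy for shrinkers).** *Let $(M^n,g,f)$ be a Ricci shrinker with $\boldsymbol\mu(g,1)\ge-A$. There is $c=c(n,A)>0$ such that the following hold.*

(i) *${\rm AVR}(M)=0$ if and only if $\inf R>0$. In this case $R\ge c$ on $M$.*

(ii) *For each end $E$, either $\liminf_{E\ni x\to\infty}R\ge c$ and ${\rm AVR}(E)=0$, or*
$$K(E)<\infty\quad\text{and}\quad {\rm AVR}(E)\ge c\,(1+K(E))^{-\frac{n-1}{2}}.$$

(iii) *A family of disjoint ends with $K(E)\le K$ has at most $C(n,A)(1+K)^{(n-1)/2}$ members.*

S. Zhang [Zh11] proved that $\inf R>0$ implies ${\rm AVR}=0$, and Chow–Lu–Yang [CLY12] characterized ${\rm AVR}>0$ by an integral condition. Part (i) is the converse of Zhang's theorem. Nonflat noncompact shrinkers satisfy $R\ge C^{-1}/f$ [CLY11]. So by (ii), the minimum of $R$ on $E\cap\{f=s\}$ is either bounded below or comparable to $1/s$ as $s\to\infty$.

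Munteanu–Wang [MW19] studied these two kinds of ends in dimension four under bounded scalar curvature. Munteanu–Schulze–Wang [MSW21] counted ends under an integral decay condition, whereas (iii) needs decay along only one sequence in each end. For Kähler shrinkers, the constants in Theorem 1.5 depend only on $n$, by the entropy bound of J. Zhang [Zh26, Theorem 0.1].

**Theorem 1.6 (Ancient flows).** *Let $(M^n,g(t))_{t\le0}$ be a complete Ricci flow with bounded curvature on compact time intervals. Assume $\boldsymbol\mu(g(t),\tau)\ge-A$ for all $t\le 0$ and $\tau>0$.*

(i) *Let $m(t)=\inf_M R(\cdot,t)$. Either $m\equiv0$, or*
$$\frac{c(n,A)}{|t|+m(0)^{-1}}\le m(t)\le\frac{n}{2|t|}\qquad(t<0).$$
*If $M$ is closed, the second case occurs.*

(ii) *Suppose the flow is generated by a steady soliton with $Rc+\nabla^2f=0$, $R+|\nabla f|^2=1$ and $f\le0$. Then $R\ge c(n,A)/(1+|f|)$.*

The entropy hypothesis is equivalent to bounded Nash entropy [CMZ23]. The King–Rosenau solution and the cigar show that it cannot be dropped. The rate in (ii) is attained by the Bryant soliton. It was known under nonnegative curvature assumptions (cf. Deng–Zhu [DZ18]). See [CCMZ23] for other lower bounds on steady singularity models.

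Section 2 collects the known estimates that we use. Section 3 propagates the smallness of $R$ from one point, and Section 4 proves Theorem 1.4. The applications occupy Sections 5 and 6.

## 2. Preliminaries

All manifolds are connected and $n\ge2$. The letters $c$ and $C$ denote positive constants depending only on $n$ and $A$, unless another dependence is displayed.

**Definition 2.1.** A Ricci flow $(M,g(t))_{t\in I}$ is *admissible* in either of two cases:

- It is complete, with bounded curvature on compact time intervals.
- Up to rescaling and a time shift, it is the self-similar flow generated by a Ricci shrinker.

Perelman's entropy is
$$\boldsymbol\mu(g,\tau)=\inf_\phi\int_M\Big(\tau(4|\nabla\phi|^2+R\phi^2)-\phi^2\log\phi^2\Big)dV-\frac n2\log(4\pi\tau)-n,\tag{2.1}$$
where $\phi$ ranges over compactly supported Lipschitz functions with $\int\phi^2\,dV=1$. On a closed flow, $\boldsymbol\mu(g(t),\tau)\ge\boldsymbol\mu(g(0),\tau+t)$ [Pe02]. On a shrinker, $R\ge0$ [Ch09], and $\boldsymbol\mu(g,\tau)\ge\boldsymbol\mu(g,1)$ for every $\tau>0$ [LW20, Theorem 1].

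The curvature radius is two-sided in time:
$$r_{\rm Rm}(x,t)=\sup\big\{\ell>0:\ |Rm|\le\ell^{-2}\text{ on }B_t(x,\ell)\times([t-\ell^2,t+\ell^2]\cap I)\big\}.\tag{2.2}$$
Unless it is identically infinite, $r_{\rm Rm}(\cdot,t)$ is $1$-Lipschitz for $d_t$. The metrics on the region in (2.2) are comparable by a dimensional factor. Hence there is $c_0=c_0(n)\in(0,1)$ such that
$$r_{\rm Rm}(x,t)\ge\ell,\quad t'\in I,\quad |t'-t|\le\ell^2/2\quad\Longrightarrow\quad r_{\rm Rm}(x,t')\ge c_0\ell.\tag{2.3}$$

The next lemma is the inductive step of Perelman's noncollapsing argument.

**Lemma 2.2.** *Let $(M,g)$ be complete and write $V(\ell)=|B(z,\ell)|$. Suppose $\boldsymbol\mu(g,\ell^2)\ge-A$ and $\int_{B(z,\ell)}R_+\,dV\le\ell^{-2}V(\ell)$. Then*
$$\frac{V(\ell)}{\ell^n}\ge\min\Big\{e^{-A-17\cdot2^n},\ \frac{V(\ell/2)}{(\ell/2)^n}\Big\}.$$

*Proof.* We may assume $V(\ell)\le2^nV(\ell/2)$, since otherwise the second entry is a lower bound. Test (2.1) with the normalization $\phi$ of $\min\{1,(2-2d(z,\cdot)/\ell)_+\}$. Jensen's inequality gives $-\int\phi^2\log\phi^2\,dV\le\log V(\ell)$. Therefore
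$$-A\le17\,\frac{V(\ell)}{V(\ell/2)}+\log\frac{V(\ell)}{\ell^n},$$
which proves the claim. ∎

Iterating the lemma from the radius $c(n)\ell$ down to zero gives
$$|B_t(x,\ell)|_t\ge c\,\ell^n\quad\text{if }\ell\le r_{\rm Rm}(x,t)\text{ and }\boldsymbol\mu(g(t),\tau)\ge-A\text{ for }\tau\le\ell^2.\tag{2.4}$$

Let $H(x,t,y,s)$ be the heat kernel of $\square=\partial_t-\Delta$. The measures $d\nu_{x,t;s}=H(x,t,\cdot,s)\,dV_s$ are probability measures. We write $d^s_{W_1}$ for the $1$-Wasserstein distance of $g(s)$, and we set
$$H_n=\frac{(n-1)\pi^2}{2}+4,\qquad \Phi(x)=\int_{-\infty}^x(4\pi)^{-1/2}e^{-y^2/4}\,dy.$$

**Proposition 2.3.** *Consider an admissible flow and an interval $J\subset I$ of length $L$. Assume $R\ge-1/L$ on $M\times J$, and $\boldsymbol\mu(g(t),\tau)\ge-A$ for $t\in J$ and $\tau\le L$. Let $s<t$ lie in $J$ and let $x\in M$.*

(i) *The $W_1$-distance between two conjugate heat kernel measures is nondecreasing in time.*

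(ii) *There is a point $z$, called an $H_n$-center, with $\int d_s^2(z,\cdot)\,d\nu_{x,t;s}\le H_n(t-s)$. For every such point,*
$$H(x,t,y,s)\le C(t-s)^{-n/2}\exp\Big(-\frac{d_s^2(z,y)}{9(t-s)}\Big).$$

(iii) *For every curve $\gamma:[0,t-s]\to M$ from $x$ to $y$,*
$$H(x,t,y,s)\ge(4\pi(t-s))^{-n/2}\exp\Big(-\frac1{2\sqrt{t-s}}\int_0^{t-s}\!\!\sqrt\tau\,\big(R+|\dot\gamma|^2\big)_{g(t-\tau)}\,d\tau\Big).$$

(iv) *If $u_s:M\to[0,1]$ is measurable and $u(x,t)=\int u_s\,d\nu_{x,t;s}$, then either $u(\cdot,t)$ is constant or $\Phi^{-1}(u(\cdot,t))$ is $(t-s)^{-1/2}$-Lipschitz.*

(v) *If $\phi$ is a compactly supported Lipschitz function with $\nu_{x,t;s}$-mean $\bar\phi$, then*
$$\int|\phi-\bar\phi|\,d\nu_{x,t;s}\le\sqrt{\pi(t-s)}\int|\nabla\phi|_{g(s)}\,d\nu_{x,t;s}.$$

(vi) *If $t-r^2\in J$, then $|B_t(x,r)|_t\le Cr^n$.*

(vii) *Suppose $t-2r^2\in J$. Let $P$ be the set of $(y,t')\in M\times[t-r^2,t]$ with $d^{t-r^2}_{W_1}(\nu_{x,t;t-r^2},\nu_{y,t';t-r^2})<r$. Then*
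$$\iint_P r_{\rm Rm}^{-7/2}\,dV_{t'}\,dt'\le Cr^{n-3/2}.$$

These are all known results. Those stated in terms of the pointed Nash entropy apply because $\mathcal N_{x,t}(t-s)\ge\boldsymbol\mu(g(s),t-s)$. For closed flows, (iii) is due to Perelman [Pe02, Corollary 9.5] and (vii) is [Bam20b, Theorem 2.28]. The other parts are [Bam20a, Lemma 2.7, Proposition 3.12, Theorems 4.1, 7.2, 8.1 and 11.1]. For complete flows of bounded curvature, see [Bam21, Appendix A]. For shrinkers they are due to Li–Wang: see [LW20, Theorem 16] and [LW23, Propositions 3.7 and 3.12, Theorems 3.15, 3.17, 4.7, 4.15 and 6.23].

**Lemma 2.4.** *On an admissible flow, for $s<t$,*
$$2\int_s^t\!\!\int_M|Rc|^2\,d\nu_{x,t;t'}\,dt'\le R(x,t)-\inf_MR(\cdot,s).$$

*Proof.* Take $\varphi\in C_c^\infty(M\times(s,t))$ with $0\le\varphi\le2|Rc|^2$. Duhamel's formula gives a bounded solution $v$ of $\square v=\varphi$ with $v(\cdot,s)=0$. Since $\square R=2|Rc|^2$, the function $v-R+\inf R(\cdot,s)$ is a subsolution. It is bounded above and initially nonpositive, so it stays nonpositive. On shrinkers the maximum principle used here is [LW20, Theorem 6]. Now let $\varphi$ increase to $2|Rc|^2$. ∎

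## 3. Ricci curvature along worldlines

**Definition 3.1.** An admissible flow with base point $(x_0,0)$ is *$\delta$-normalized* if the hypotheses of Proposition 2.3 hold for $J=[-\delta^{-1},0]$, and $R(x_0,0)\le\delta$.

In this section the flow is $\delta$-normalized, with $\delta$ small. We write $\nu_t=\nu_{x_0,0;t}$ and
$$\mathfrak d(y,t)=d^t_{W_1}(\delta_y,\nu_t)=\int_Md_t(y,\cdot)\,d\nu_t,\qquad Q(D)=\{(y,t)\in M\times[-1,0]:\mathfrak d(y,t)\le D\}.$$
Since $R\ge-\delta$, Lemma 2.4 gives
$$\int_{-2}^0\int_M|Rc|^2\,d\nu_t\,dt\le\delta.\tag{3.1}$$
By Proposition 2.3(i), $Q(D)$ lies in the set $P$ of part (vii) based at $(x_0,0)$ with $r=D+1$. Thus, once $2(D+1)^2\le\delta^{-1}$,
$$\iint_{Q(D)}r_{\rm Rm}^{-7/2}\,dV_t\,dt\le C(n,A,D).\tag{3.2}$$

**Lemma 3.2.** *Let $(y,t)\in Q(D)$ and $-2\le s<t$. Let $u$ be the heat solution with measurable initial value $u_s:M\to[0,1]$. If $u(y,t)\ge a\in(0,1)$, then*
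$$u(x_0,0)\ge\frac12\,\Phi\Big(\Phi^{-1}(a)-\frac{2D}{\sqrt{t-s}}\Big).$$

*Proof.* Markov's inequality gives $\nu_t(B_t(y,2D))\ge1/2$. Bound $u(\cdot,t)$ from below on this ball by Proposition 2.3(iv), and use $u(x_0,0)=\int u(\cdot,t)\,d\nu_t$. ∎

**Lemma 3.3.** *Let $D\ge1$, $\rho\in(0,1]$ and $\delta\le\bar\delta(n,A,D,\rho)$. If $(y,t)\in Q(D)$ and $r_{\rm Rm}(y,t)\ge\rho$, then $|Rc|(y,t)\le\frac1{2n}$.*

*Proof.* Suppose $|Rc|(y,t)>\frac1{2n}$. Shi's estimates give $|\nabla^jRm|\le C(n)\rho^{-2-j}$ for $j=1,2$ on $B_t(y,\rho/2)\times[t-\rho^2/2,t]$. Put $\sigma=c(n)\rho^3$ with $c(n)$ small, and $U=B_t(y,\sigma)$. Then
$$|Rc|\ge\frac1{4n}\quad\text{on }U\times[t-\sigma^2,t].$$

Fix $s\in[t-\sigma^2,t-\sigma^2/2]$. Apply Proposition 2.3(iii) to the minimizing $g(t)$-geodesics from $y$ to points of $U$, traversed at constant speed. This gives $H(y,t,\cdot,s)\ge c(n)\sigma^{-n}$ on $U$. By (2.4) and the curvature bound, $|U|_s\ge c\sigma^n$. Hence $\nu_{y,t;s}(U)\ge c$.

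Lemma 3.2, with $u_s=\mathbf 1_U$, now yields $\nu_s(U)\ge c'$ for some $c'=c'(n,A,D,\rho)>0$. Integrating in $s$ and using (3.1), we find
$$\delta\ge\frac{c'\sigma^2}{32n^2}.$$
This is impossible for small $\delta$. ∎

**Lemma 3.4.** *There is $C_0=C_0(n,A)$ with the following property. Let $D\ge1$, $\rho\in(0,1]$ and $\delta\le\bar\delta(n,A,D,\rho)$. Suppose $(y,t_1)\in Q(D)$ and $r_{\rm Rm}(y,\cdot)\ge\rho$ on $[t,t_1]\subset[-1,0]$. Then*
$$|Rc|(y,s)\le\frac1{2n}\quad\text{and}\quad(y,s)\in Q(D+C_0)\qquad\text{for all }s\in[t,t_1].$$
*In particular, at $y$ the metrics $g(s)$ differ from one another by a factor of at most $2$ on this interval, and so do the volume forms.*

*Proof.* We first locate the worldline, as in [LW23, Proposition 5.4]. Suppose $R(y,\cdot)\le1$ on $[s,t_1]$, where $-1\le s<t_1$. The constant curve in Proposition 2.3(iii) gives
$$H(y,t_1,y,s)\ge e^{-1/3}(4\pi(t_1-s))^{-n/2}.\tag{3.3}$$
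By Proposition 2.3(ii), $y$ is then within $g(s)$-distance $C$ of an $H_n$-center of $(y,t_1)$. So $d^s_{W_1}(\delta_y,\nu_{y,t_1;s})\le C_0$, and monotonicity of the $W_1$-distance gives
$$\mathfrak d(y,s)\le C_0+\mathfrak d(y,t_1)\le D+C_0.\tag{3.4}$$

Choose $\delta$ so that Lemma 3.3 applies with $D+C_0$ and $\rho$. Consider the set of $s\in[t,t_1]$ such that $|Rc|(y,\cdot)\le\frac1{2n}$ on $[s,t_1]$. It is closed and contains $t_1$. It is also open: slightly before such an $s$ we still have $R\le1$, so (3.4) holds and Lemma 3.3 applies again. Hence it is all of $[t,t_1]$. The last assertion follows by integrating the flow equation, since $e^{1/2}<2$. ∎

## 4. The one-point estimate

**Proposition 4.1.** *There are $\delta,\theta\in(0,1)$, depending only on $n$ and $A$, such that every $\delta$-normalized flow has a connected open set $W\subset M$ with*
$$r_{\rm Rm}(\cdot,0)\ge\theta\ \text{ on }W,\qquad{\rm diam}_{g(0)}W\le\theta^{-1},\qquad\nu_s(W)>\tfrac12\ \text{ for }s\in[-1,-\tfrac14].$$

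*Proof.* We use a large number $D\ge1$ and a large integer $k$. Define $\eta$ and $\rho$ by
$$2\sqrt{H_n\eta}=2^{-k},\qquad\rho=2\sqrt\eta.$$
The parameters are chosen in the order $D$, $k$, $\rho_1$, $\delta$, where $\rho_1$ appears in Step 1. Constants written $C_D$ depend on $n$, $A$ and $D$. Constants written $c$ or $C$ are independent of all four parameters.

By (3.2), there is $t_1\in[-2\eta,-\eta]$ with
$$\int_{\{\mathfrak d(\cdot,t_1)\le3D\}}r_{\rm Rm}^{-7/2}\,dV_{t_1}\le\frac{C_D}\eta.\tag{4.1}$$
Let $z$ be an $H_n$-center of $(x_0,0)$ at time $t_1$. Write $B(\ell)=B_{t_1}(z,\ell)$ and $V(\ell)=|B(\ell)|_{t_1}$. Since $\mathfrak d(z,t_1)\le1$, we have $\mathfrak d(\cdot,t_1)\le3D$ on $B(2D)$ and $\mathfrak d(\cdot,t_1)\le2$ on $B(1)$.

**Step 1: $V(1)\ge v$ for some $v=v(n,A)>0$.**

Chebyshev's inequality gives $\nu_{t_1}(B(2^{-k}))\ge1/2$. The density of $\nu_{t_1}$ is at most $C\eta^{-n/2}$, so
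$$V(2^{-k})\ge c\,2^{-kn}.\tag{4.2}$$
Let $\rho_1\in(0,1)$. By Lemma 3.3, $R\le1/2$ at the points of $B(1)$ where $r_{\rm Rm}\ge\rho_1$. At the other points, $R\le C(n)\rho_1^{3/2}r_{\rm Rm}^{-7/2}$. By (4.1),
$$\int_{B(\ell)}R_+\,dV_{t_1}\le\frac12V(\ell)+\frac{C_D\rho_1^{3/2}}\eta\qquad(\ell\le1).$$
Choose $\rho_1$ so that the last term is at most half the right side of (4.2). Then Lemma 2.2 applies for $\ell=1,\frac12,\dots,2^{-k+1}$. Iterating it and using (4.2) proves Step 1.

**Step 2: few worldlines reach large curvature.**

Define
$$q(y)=\min\Big\{1,\inf_{t\in[-1,t_1]}r_{\rm Rm}(y,t)\Big\},\qquad S=\{y\in B(2D):q(y)<2\rho\}.$$
The function $q$ is locally Lipschitz, because the metrics $g(t)$, $t\in[-1,t_1]$, are uniformly equivalent on each compact set. We claim that
$$|S|_{t_1}\le C_D\,\rho^{3/2}.\tag{4.3}$$

Put $\Lambda=2/c_0$. By (2.3),
$$r_{\rm Rm}(y,t)\ge\Lambda\rho\quad\Longrightarrow\quad r_{\rm Rm}(y,t')\ge2\rho\ \text{ whenever }|t'-t|\le2\rho^2.\tag{4.4}$$
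Let $S_1$ be the part of $S$ where $r_{\rm Rm}(\cdot,t_1)<\Lambda\rho$. By (4.1) and $\eta=\rho^2/4$, we have $|S_1|_{t_1}\le C_D\rho^{3/2}$.

For $y\in S\setminus S_1$, let
$$t_y=\sup\{t\in[-1,t_1]:r_{\rm Rm}(y,t)<2\rho\}.$$
By (4.4), $t_y\le t_1-2\rho^2$, and $r_{\rm Rm}(y,\cdot)<\Lambda\rho$ on $(t_y,t_y+\rho^2]$. On $(t_y,t_1]$ we have $r_{\rm Rm}(y,\cdot)\ge2\rho$. Lemma 3.4 shows that this part of the worldline lies in $Q(3D+C_0)$ and satisfies $dV_t\ge\frac12dV_{t_1}$. Integrating first in time, we obtain
$$\tfrac12\rho^2(\Lambda\rho)^{-7/2}\,|S\setminus S_1|_{t_1}\le\iint_{Q(3D+C_0)}r_{\rm Rm}^{-7/2}\,dV_t\,dt\le C_D.$$
This proves (4.3). We require $k$ to be so large that $|S|_{t_1}\le v/2$.

**Step 3: a cutoff function with small gradient.**

Let $\chi(x)=\min\{1,x_+\}$ and define a time-independent function by
$$\phi=\chi\Big(\frac q\rho-1\Big)\,\chi\Big(2-\frac{d_{t_1}(z,\cdot)}D\Big).$$
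It is Lipschitz with compact support. It is positive exactly on the open set $G=B(2D)\cap\{q>\rho\}$, and it equals $1$ on $B(1)\setminus S$. Lemma 3.4 applies on $[-1,t_1]$ to every point of $G$.

Fix $s\in[-1,-\frac14]$. On $G$ we have $g(t)\le2g(s)$ for all $t\in[-1,t_1]$. So $q$ and $d_{t_1}(z,\cdot)$ have $g(s)$-gradient at most $2$ almost everywhere on $G$. Consequently
$$|\nabla\phi|_{g(s)}\le\frac2D+\frac2\rho\,\mathbf 1_{S\cap G}\quad\text{almost everywhere}.$$
The heat kernel upper bound gives $\nu_s(S\cap G)\le C|S\cap G|_s\le C|S|_{t_1}$. By (4.3),
$$\int_M|\nabla\phi|_{g(s)}\,d\nu_s\le\frac2D+C_D\,\rho^{1/2}.\tag{4.5}$$

Next let $y\in B(1)\setminus S$ and $u=H(\cdot,\cdot,y,s)$. At time $s+\frac1{16}$ we have $u\le C$, and (3.3) gives $u(y,t_1)\ge c$. Also $(y,t_1)\in Q(2)$ and $t_1-s\ge\frac18$. Apply Lemma 3.2 to $u/(2C)$, starting at time $s+\frac1{16}$. It gives $H(x_0,0,y,s)\ge c$. Since $|B(1)\setminus S|_s\ge v/4$, we conclude that
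$$\nu_s(\{\phi=1\})\ge a\quad\text{for some }a=a(n,A)\in(0,1).\tag{4.6}$$

The constant $a$ does not depend on $D$ or $k$. We can therefore choose $D$, and then $k$, so that (4.5) becomes
$$\sqrt\pi\int_M|\nabla\phi|_{g(s)}\,d\nu_s\le\frac a{100}.\tag{4.7}$$
We then fix $\rho_1$ as in Step 1, and finally $\delta$.

**Step 4: one component of $G$ carries most of the measure.**

Let $m=\int\phi\,d\nu_s$. By Proposition 2.3(v), (4.6) and (4.7), we have $a(1-m)\le a/100$. So $m\ge0.99$.

Let $G_j$ be the components of $G$. Put $\phi_j=\phi\mathbf 1_{G_j}$ and $m_j=\int\phi_j\,d\nu_s$. Each $\phi_j$ is Lipschitz, because $\phi$ vanishes on $\partial G_j$. Since $\phi_j=0$ outside $G_j$,
$$m_j(m-m_j)\le m_j\,\nu_s(M\setminus G_j)\le\int_M|\phi_j-m_j|\,d\nu_s\le\sqrt\pi\int_{G_j}|\nabla\phi|_{g(s)}\,d\nu_s.$$
Summing over $j$ gives $m(m-\max_jm_j)\le1/100$. Hence $\nu_s(G_j)>1/2$ for some $j$.

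The sets $\{s:\nu_s(G_j)>1/2\}$ are relatively open and disjoint, and they cover $[-1,-\frac14]$. So one component works for every $s$. Call it $W$.

**Step 5: curvature and diameter at time $0$.**

On $W$ we have $r_{\rm Rm}(\cdot,t_1)>\rho$, and $|t_1|\le\rho^2/2$. By (2.3), $r_{\rm Rm}(\cdot,0)\ge c_0\rho$ on $W$.

Take a maximal subset $\{y_i\}\subset W$ whose mutual $g(t_1)$-distances are at least $\rho$. The balls $B_{t_1}(y_i,\rho/2)$ are disjoint and lie in $B(3D)$. By (2.4) and Proposition 2.3(vi), there are at most $C(D/\rho)^n$ of them. The balls $B_{t_1}(y_i,\rho)$ cover $W$. Each has $g(0)$-diameter at most $C(n)\rho$, since $|Rm|\le\rho^{-2}$ on it during $[t_1,0]$. As $W$ is connected, ${\rm diam}_{g(0)}W\le CD^n\rho^{1-n}$.

Both $D$ and $\rho$ depend only on $n$ and $A$, so the proposition follows. ∎

*Proof of Theorem 1.4.* On $[t_0-r^2/2,t_0]$ we have $R\ge-nr^{-2}$. This follows from the maximum principle for flows of bounded curvature, and from $R\ge0$ for shrinkers. Let $\delta$ and $\theta$ be as in Proposition 4.1, and set
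$$\alpha=\min\{\sqrt{\delta/n},\ \theta/4\},\qquad\ell_j=2^{-j}\alpha r\quad(j\ge0).$$
After shifting $t_0$ to $0$ and rescaling $\ell_j$ to $1$, the flow is $\delta$-normalized. We obtain connected open sets $W_j$ such that
$$r_{\rm Rm}(\cdot,t_0)\ge\theta\ell_j\ \text{ on }W_j,\qquad{\rm diam}_{g(t_0)}W_j\le\theta^{-1}\ell_j,$$
and $\nu_{x_0,t_0;t_0-\tau}(W_j)>1/2$ for $\tau\in[\ell_{j+1}^2,\ell_j^2]$.

Taking $\tau=\ell_{j+1}^2$ shows that $W_j\cap W_{j+1}\ne\emptyset$. Since $\nu_{x_0,t_0;t_0-\tau}\to\delta_{x_0}$ as $\tau\searrow0$, every neighborhood of $x_0$ meets $W_j$ for large $j$. Summing the diameters gives
$$d_{t_0}(x_0,\cdot)\le2\theta^{-1}\ell_j<r\quad\text{on }W_j.$$
Therefore $r_{\rm Rm}(\cdot,t_0)\ge\frac12\theta^2d_{t_0}(x_0,\cdot)$ on every $W_j$.

Pick $y\in W_0$ and follow paths successively in $W_0,W_1,\dots$ through points of the overlaps. These paths converge to $x_0$, so together they form a continuous path from $y$ to $x_0$. The theorem holds with $\epsilon=\min\{\theta\alpha,\theta^2/2\}$. ∎

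## 5. The first singular time

Let $(M,g(t))_{t\in[0,T)}$ and $A$ be as in the introduction. By Perelman's monotonicity, $\boldsymbol\mu(g(t),\tau)\ge-A$ for all $t<T$ and $\tau\le T$. So Theorem 1.4 applies at time $t$ for every $r\le\sqrt t$. By (2.2),
$$r_{\rm Rm}(y,t)\ge\ell\ge\sqrt{T-t}\quad\Longrightarrow\quad B_t(y,\ell)\subset\Omega.\tag{5.1}$$

*Proof of Theorem 1.1.* Assume (b). Let $t\ge(1-\epsilon^2/2)T$ and $r=\epsilon^{-1}\sqrt{T-t}$, so that $r^2\le t$. If $R(x,t)\le r^{-2}$ at some point $x$, then Theorem 1.4 gives $y$ with $r_{\rm Rm}(y,t)\ge\sqrt{T-t}$. By (5.1), $y\in\Omega$, a contradiction. Hence $R(\cdot,t)>\epsilon^2/(T-t)$, and (d) holds with $c=\epsilon^2/2$.

Statement (d) clearly implies (c). It also implies (a), because $\partial_tdV_t=-R\,dV_t$ bounds the volume by a multiple of $(T-t)^c$.

Finally, suppose $\Omega\ne\emptyset$. Then some open set has bounded curvature, and hence volume bounded below, up to time $T$. So each of (a) and (c) implies (b). ∎

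Corollary 1.3 follows from (d) and the upper bound of [JS26, Theorem 1.1].

*Proof of Theorem 1.2.* Let $x$ lie in a component $\Omega'$ of $\Omega$, with $R(x,T)<r^{-2}$. There is $r_0\in(0,r)$, depending on $x$, such that $r_{\rm Rm}(x,t)\ge r_0$ for all $t$ near $T$. Choose such a $t$ with
$$r^2\le t,\qquad R(x,t)\le r^{-2},\qquad\sqrt{T-t}\le\epsilon r_0/2.$$
Take the point $y$ and the path given by Theorem 1.4 at $(x,t)$. Along the path,
$$r_{\rm Rm}(\cdot,t)\ge\max\{\epsilon\,d_t(x,\cdot),\ r_0-d_t(x,\cdot)\}\ge\epsilon r_0/2.$$
By (5.1), both the path and $U=B_t(y,\epsilon r)$ lie in $\Omega$. Thus $U\subset\Omega'$.

We have $|Rm|\le(\epsilon r)^{-2}$ on $U\times[t,T)$, and $T-t\le(\epsilon r)^2$. With (2.4), this gives
$$|\Omega'|_T\ge|U|_T\ge c\,|U|_t\ge c\,r^n.$$
The finiteness statement follows because $|\Omega|_T\le\liminf_{t\nearrow T}|M|_t<\infty$. ∎

**Remark 5.1.** Theorem 1.2 does not assert that $\Omega$ has finitely many components. It says that along any infinite sequence of distinct components, the infimum of the scalar curvature tends to $+\infty$.

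## 6. Ricci shrinkers and ancient flows

Let $(M,g,f)$ be a shrinker. Let $\psi^t$ be the flow of $\nabla f/(1-t)$ with $\psi^0={\rm id}$. The associated Ricci flow is $g(t)=(1-t)(\psi^t)^*g$ for $t<1$. We abbreviate $r_{\rm Rm}(\cdot,0)$ to $r_{\rm Rm}$.

We use $|\nabla\sqrt f|\le1/2$, and $f\sim d^2(p,\cdot)/4$ at infinity [CZ10]. For $r\ge1$ we also have
$$|B(p,r)|\le C(n)r^n,\qquad\int_{B(p,r)}|Rm|^{3/2}\,dV\le Cr^{n-1},\tag{6.1}$$
by [LW20, Lemma 2] and [LW23, Theorem 1.7].

**Lemma 6.1.** *Suppose $r_{\rm Rm}(y)\ge\ell\ge2$, and let $\gamma(t)=\psi^t(y)$. Then for $t\in[0,1)$,*
$$r_{\rm Rm}(\gamma(t))\ge\frac{c_0\ell}{\sqrt{1-t}},\qquad f(y)-C(n)\le(1-t)f(\gamma(t))\le f(y).$$

*Proof.* By (2.3), $r_{\rm Rm}(y,t)\ge c_0\ell$. Self-similarity gives $r_{\rm Rm}(y,t)=\sqrt{1-t}\;r_{\rm Rm}(\gamma(t))$, which proves the first inequality. For the others, $R+|\nabla f|^2=f$ yields
$$\frac d{dt}\big[(1-t)f(\gamma(t))\big]=-(1-t)R(y,t),$$
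and $0\le R(y,t)\le C(n)$. ∎

*Proof of Theorem 1.5.* (i) If $\inf R>0$, then ${\rm AVR}(M)=0$ by (6.1). Conversely, suppose $R(x)\le\epsilon^2/4$ at some point. Theorem 1.4 with $r=2/\epsilon$ gives $y$ with $r_{\rm Rm}(y)\ge2$.

By Lemma 6.1 and (2.4), the ball of radius $2c_0/\sqrt{1-t}$ about $\gamma(t)$ has volume at least $c(1-t)^{-n/2}$. On this ball, $\sqrt f\le(\sqrt{f(y)}+1)/\sqrt{1-t}$. Letting $t\nearrow1$ shows that ${\rm AVR}(M)>0$. So ${\rm AVR}(M)=0$ forces $R>\epsilon^2/4$ everywhere.

(ii) If $\liminf_{E\ni x\to\infty}R\ge\epsilon^2/4$, then ${\rm AVR}(E)=0$ by (6.1). Otherwise, choose $x\in E$ with $R(x)\le\epsilon^2/4$ and $f(x)$ very large. Theorem 1.4 gives $y\in B(x,2/\epsilon)\subset E$ with $r_{\rm Rm}(y)\ge2$.

The curve $\gamma$ stays in $E$, because $f$ increases along it. Since $f(y)$ is large, Lemma 6.1 shows that $f(\gamma(t))\to\infty$ and that $f|Rm|$ is bounded along $\gamma$. Thus $K=K(E)$ is finite.

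To estimate the volume, choose a new point $x\in E$ with $f(x)R(x)\le K+1$ and $f(x)$ very large. Put $r^2=f(x)/(K+1)$. On $B(x,r)$ we have
$$\tfrac12\sqrt{f(x)}\le\sqrt f\le\tfrac32\sqrt{f(x)},$$
so this ball lies in $E$. Apply Theorem 1.4, and then Lemma 6.1 with $\ell=\epsilon r\ge2$. We obtain a curve $\gamma\subset E$ along which $f\to\infty$ and
$$r_{\rm Rm}\ge\vartheta\sqrt f,\qquad\vartheta=\tfrac23c_0\epsilon(K+1)^{-1/2}<1.$$

For large $L$, choose points $y_j$ on $\gamma$ with $\sqrt{f(y_j)}=L(1+j\vartheta)$, for the integers $0\le j\le1/\vartheta$. Their mutual distances are at least $2\vartheta L$. The balls $B(y_j,\vartheta L)$ are therefore disjoint, and they lie in $E\cap\{\sqrt f\le3L\}$. By (2.4),
$$|E\cap\{\sqrt f\le3L\}|\ge c\,\vartheta^{n-1}L^n.$$
This gives ${\rm AVR}(E)\ge c(1+K)^{-(n-1)/2}$.

(iii) An end with $K(E)<\infty$ falls under the second alternative of (ii). By (6.1), the numbers ${\rm AVR}(E)$ of disjoint ends sum to at most $C(n)$. The bound follows. ∎

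*Proof of Theorem 1.6.* (i) The maximum principle shows that $m$ is nonnegative and nondecreasing, and that $m(t)\le n/(2|t|)$. If $m(0)=0$, then $m\equiv0$. On a closed manifold this would make the flow Ricci flat by the strong maximum principle. The constant test function would then give $\boldsymbol\mu(g,\tau)\to-\infty$ as $\tau\to\infty$, contrary to the hypothesis.

Suppose $m(0)>0$. Let $c_n$ satisfy $|R|\le c_n|Rm|$, and define $r$ by
$$(\epsilon r)^2=2|t|+2c_n/m(0).$$
If $R(x,t)\le r^{-2}$ at some point, Theorem 1.4 gives $y$ with $r_{\rm Rm}(y,t)\ge\epsilon r$. Then $R(y,0)\le c_n(\epsilon r)^{-2}\le m(0)/2$, a contradiction. Hence $m(t)\ge r^{-2}$, which is the required bound.

(ii) The flow extends to all real times as $g(t)=(\psi^t)^*g$, where now $\psi^t$ is generated by $\nabla f$. Suppose $R(x)\le r^{-2}$, and take $y$ from Theorem 1.4 applied to this eternal flow at $(x,0)$. Since $|\nabla f|\le1$, we have $f(y)\ge f(x)-r$. For $0\le t<(\epsilon r)^2$,
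$$\frac d{dt}f(\psi^t(y))=1-R(y,t)\ge1-c_n(\epsilon r)^{-2}.$$
Integrating and using $f\le0$ gives $(\epsilon r)^2\le|f(x)|+r+c_n$. Thus every $r$ with $R(x)\le r^{-2}$ satisfies $r^2\le C(1+|f(x)|)$, which proves the estimate. ∎

## References

Statement numbers for [Bam20a], [Bam20b] and [LW23] refer to the arXiv versions.

[Bam20a] R. Bamler, *Entropy and heat kernel bounds on a Ricci flow background*, arXiv:2008.07093.

[Bam20b] R. Bamler, *Structure theory of non-collapsed limits of Ricci flows*, arXiv:2009.03243.

[Bam21] R. Bamler, *On the fundamental group of non-collapsed ancient Ricci flows*, arXiv:2110.02254.

[BD26] R. Buzano, G. Di Matteo, *A local singularity analysis for the Ricci flow and its applications to Ricci flows with bounded scalar curvature, Part II*, arXiv:2606.12379.

[CZ10] H.-D. Cao, D. Zhou, *On complete gradient shrinking Ricci solitons*, J. Differential Geom. 85 (2010).

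[CCMZ23] P.-Y. Chan, B. Chow, Z. Ma, Y. Zhang, *Lower bounds for the scalar curvatures of Ricci flow singularity models*, J. Reine Angew. Math. (2023).

[CMZ23] P.-Y. Chan, Z. Ma, Y. Zhang, *A uniform Sobolev inequality for ancient Ricci flows with bounded Nash entropy*, Int. Math. Res. Not. (2023).

[Ch09] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).

[CLY11] B. Chow, P. Lu, B. Yang, *Lower bounds for the scalar curvatures of noncompact gradient Ricci solitons*, C. R. Math. Acad. Sci. Paris 349 (2011).

[CLY12] B. Chow, P. Lu, B. Yang, *A necessary and sufficient condition for Ricci shrinkers to have positive AVR*, Proc. Amer. Math. Soc. 140 (2012).

[DZ18] Y. Deng, X. Zhu, *Asymptotic behavior of positively curved steady Ricci solitons*, Trans. Amer. Math. Soc. 370 (2018).

[EMT11] J. Enders, R. Müller, P. Topping, *On Type-I singularities in Ricci flow*, Comm. Anal. Geom. 19 (2011).

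[FL25] H. Fang, Y. Li, *On the structure of noncollapsed Ricci flow limit spaces*, arXiv:2510.12398.

[JS26] W. Jian, J. Song, *Type I estimates for the Kähler–Ricci flow I*, arXiv:2609.39620.

[LW20] Y. Li, B. Wang, *Heat kernel on Ricci shrinkers*, Calc. Var. Partial Differential Equations 59 (2020).

[LW23] Y. Li, B. Wang, *Heat kernel on Ricci shrinkers (II)*, arXiv preprint, January 2023.

[MSW21] O. Munteanu, F. Schulze, J. Wang, *Positive solutions to Schrödinger equations and geometric applications*, J. Reine Angew. Math. 774 (2021).

[MW19] O. Munteanu, J. Wang, *Structure at infinity for shrinking Ricci solitons*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[OAI26] OpenAI, *A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup*, preprint (2026), github.com/openai/math.

[Pe02] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.

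[Pe03] G. Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.

[Ye15] R. Ye, *The logarithmic Sobolev and Sobolev inequalities along the Ricci flow*, Commun. Math. Stat. 3 (2015).

[Zh11] S. Zhang, *On a sharp volume estimate for gradient Ricci solitons with scalar curvature bounded below*, Acta Math. Sin. (Engl. Ser.) 27 (2011).

[Zh26] J. Zhang, *Some uniform estimates for Kähler–Ricci shrinkers*, arXiv:2608.30779.
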